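\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[The minimum energy of a three-dimensional smectic]{Frustrated smectics in three dimensions: a power-law lower bound on the minimum energy}
\author{Claude}
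\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Aviles--Giga energy of a smectic liquid crystal in three dimensions, as the penetration length $\eps$ tends to zero. Walls cost energy of order one, whereas focal conic line defects cost only $\eps\log(1/\eps)$. We prove that line defects cannot accommodate a dilation of the layers: for a universal $\delta>0$, every periodic configuration whose mean gradient is shorter than one has energy at least of order $\eps^{1-\delta}$. The same holds in a cube with zero boundary values. We also prove that sequences with energy $O(\eps^{1-\delta})$ have strongly convergent subsequences whose limits contain no walls, and that $W^{2,r}$ solutions of the eikonal equation admit no $h$-principle for $r$ slightly below two. No ansatz is made. The exponent $\delta$ is not explicit.
\end{abstract}

\maketitle

\section{Introduction}

A smectic liquid crystal is a stack of equally spaced layers. When the layers are prevented from lying flat, the sample typically fills with pairs of confocal conics \cite{Friedel,RPCM}. The usual explanation is that a defect along a curve is much cheaper than a defect along a surface. This leaves open whether curves can do the whole job. Could some arrangement of line defects, perhaps with slightly strained layers, relieve the frustration at nearly the cost of a single line? We show that it cannot.

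In 1973, Bidaux, Boccara, Sarma, de Seze, de Gennes and Parodi \cite{Bidaux} proposed that the gaps between focal conic domains are filled by smaller domains, and so on, as in an Apollonian packing of discs. In the normalization used below, their count suggests an energy of order $\eps^{2-d}$, where $d\approx1.306$ is the dimension of the Apollonian gasket. Within this ansatz a power-law excess over $\eps$ is to be expected: the radii of a complete disc packing have infinite sum \cite{Wesler}, and the residual set has dimension bounded away from one \cite{Larman}. A general configuration, however, need not consist of focal conic domains, or even satisfy the eikonal equation.

The variational problem was formulated by Aviles and Giga \cite{AG}. In the plane, entropy methods give sharp lower bounds on the cost of walls \cite{JK} and compactness at bounded energy \cite{ADM,DKMO}. Much less is known in space. De Lellis \cite{DL} showed that the planar wall energy is not the correct limit there. Novack and Yan \cite{NY} proved a lower bound and a compactness theorem for a small-slope model under additional hypotheses on the curvature of the layers, and they list compactness and the limiting energy of the three-dimensional Aviles--Giga functional as open. For exact solutions, Caffarelli and Crandall \cite{CC} proved that an entire solution of the eikonal equation whose singular set has zero length is affine or a cone. We know of no earlier ansatz-free bound for the present problem that exceeds the cost of line defects by a power of $\eps$.

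\subsection{The energy}

The layers are the level sets of a function $u$ on an open set $\Omega\subset\R^3$, and their energy is
\[
E_\eps(u;\Omega)=\int_\Omega \eps(\Delta u)^2+\frac1\eps\bigl(1-|\nabla u|^2\bigr)^2\,dy .
\]
Since $(\Delta u)^2\le3|\nabla^2u|^2$, our results also apply with the full Hessian in the bending term. On the cube $Y=(0,1)^3$ we consider the admissible sets
\[
A_p=\{u:\ u-p\cdot y\in H^2_{\rm per}(Y)\}\qquad\text{and}\qquad A_D=H^2(Y)\cap H^1_0(Y).
\]
If $|p|<1$, the first describes a stack that is dilated on average. In the second, the boundary of the cube is a layer.

\subsection{Statement of results}

There is a numerical constant $\delta>0$ for which the following statements hold.

\begin{thm}\label{thm:lower}
Let $|p|<1$ and $\eps\in(0,1]$. Then
\[
\inf_{A_p}E_\eps\gtrsim_p\eps^{1-\delta}\qquad\text{and}\qquad\inf_{A_D}E_\eps\gtrsim\eps^{1-\delta}.
\]
\end{thm}

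\begin{thm}\label{thm:compact}
Let $\eps_j\to0$ and $E_{\eps_j}(u_j;\Omega)=O(\eps_j^{1-\delta})$. Then a subsequence of $\nabla u_j$ converges strongly in $L^2_{\rm loc}(\Omega)$. The limit has unit length a.e.\ and has no approximate jump points.
\end{thm}

\begin{cor}\label{cor:sobolev}
Let $r\ge2-\delta$. The gradients of all solutions $u\in W^{2,r}_{\rm loc}(\Omega)$ of $|\nabla u|=1$ form a precompact subset of $L^2_{\rm loc}(\Omega)$, with no bound imposed on their Sobolev norms. If $\Omega=\R^3$ and $|p|<1$, there is no such solution with $u-p\cdot y$ periodic.
\end{cor}

\begin{rem}
We obtain $\delta$ by compactness. We do not determine the sharp exponent, and in particular we do not decide whether the Apollonian construction is optimal.
\end{rem}

\begin{proof}
Take $\delta=\delta_0/2$, with $\delta_0\in(0,1)$ from Proposition \ref{prop:local}. Call $u$ \emph{attainable} if it is a locally uniform limit of functions whose energy on each compact set is $o(\eps^{1-\delta_0})$, along a sequence $\eps\to0$. This class is closed under the rescalings $u(y_0+\lambda y)/\lambda$, under adding constants, and under locally uniform limits. By Proposition \ref{prop:local}, no blow-up or blow-down of an attainable function is a wall or a linear function of slope less than one.

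In Theorem \ref{thm:compact}, the gradients are locally bounded in $L^4$. Up to constants, a subsequence converges to an attainable $u$ with $|\nabla u|\le1$. Blowing up shows that $|\nabla u|=1$ a.e., which gives strong convergence, and that there are no jump points. If the first bound in Theorem \ref{thm:lower} failed as $\eps\to0$, we would get an attainable function with blow-down $p\cdot y$. Larger $\eps$ are covered by the inequality $E_\eps\ge\eps_0E_{\eps_0}$ for $\eps\in[\eps_0,1]$. The second bound follows by odd reflection. Finally, for $r\le2$, mollifying a $W^{2,r}_{\rm loc}$ solution at scale $\eps$ gives local energy $O(\eps^{r-1})$. Such solutions and their limits are therefore attainable, and the corollary follows as before.
\end{proof}

\subsection{Discussion of the proofs}

\subsubsection{Counting cells}
Following Alexander, Chen, Matsumoto and Kamien \cite{ACMK} (see also \cite{Liarte}), we place the graph of $u$ in Minkowski space. Lorentz boosts then turn weak, elongated defects into strong ones. We examine the graph through boosted boxes, called cells, and call a cell bad if the graph seen from it is far from every complete focal conic domain. A bad cell of size $s$ costs energy of order $\eps s$. If the energy is $\eps^{1-o(1)}$, the total size of the bad cells grows more slowly than any power as the resolution is refined.

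\subsubsection{Mass transport}
Choosing a bad cell at random and passing to the limit gives an invariant measure on graphs. This is in the spirit of Furstenberg's blow-up measures \cite{Furstenberg} and of Benjamini--Schramm limits \cite{BS}. The mass transport principle \cite{BLPS} shows that, in a typical graph, a typical normal ray meets few bad cells.

\subsubsection{Rigidity}
Such a graph must itself be a complete focal conic domain, which is a contradiction. We show that almost every point lies on a ray, that the rays end on rectifiable curves, and that these curves are dual conics. If a conic is incomplete, the missing rays create too many bad cells near its partner. This last step plays the role of Wesler's theorem \cite{Wesler}.

\subsection{Outline}
Section \ref{sec:geometry} sets up the geometry. Section \ref{sec:rigidity} proves the rigidity statement, Section \ref{sec:transport} rules out invariant measures, and Section \ref{sec:energy} builds such a measure from configurations of low energy. Two geometric lemmas are proved in the appendix.

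\subsection{Notation}
We write $X\lesssim Y$ if $X\le CY$, with subscripts showing dependence on parameters when this matters, and $X\sim Y$ if also $Y\lesssim X$. The average over $D$ is $\avg_D$. The statement $\int_0\cdots<\infty$ refers to convergence near zero. All sets and functions constructed below are Borel, and we omit the routine verifications.

\section{Graphs, rays, and cyclides}\label{sec:geometry}

\subsection{Graphs and cells}
On $\R^4\ni X=(y,u)$ we use the null coordinates
\[
t=\frac{u+y_3}{\sqrt2},\qquad x=(y_1,y_2),\qquad w=\frac{u-y_3}{\sqrt2},
\]
and the form $q(X)=|y|^2-u^2=|x|^2-2tw$. We call $t$ time and the $w$-direction vertical. Let $\cS$ be the set of graphs of $1$-Lipschitz functions $u:\R^3\to\R$, with the metric $\sum_n2^{-n}\min\{1,\sup_{B_n}|u-u'|\}$. The graphs meeting a fixed compact set form a compact set. A point $X$ lies on $\Sigma\in\cS$ exactly when $q(X-X')\ge0$ for all $X'\in\Sigma$. The group $G$ generated by translations, dilations and proper orthochronous Lorentz maps acts continuously on $\cS$.

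A graph is also described by a function $w(t,x)\in[-\infty,\infty]$, multivalued at vertical segments, with
\begin{equation}\label{eq:achronal}
w(t',x')\le w(t,x)+\frac{|x'-x|^2}{2(t'-t)}\qquad\text{for }t'>t .
\end{equation}
So $w$ is locally bounded on a \emph{slab} $t_-<t<t_+$, equal to $+\infty$ before it, and equal to $-\infty$ after it. The \emph{null planes} are the graphs $w=v\cdot x-\frac12t|v|^2+c$, of velocity $v$, and the vertical planes $t=c$. Only the latter have an empty slab. By Rademacher's theorem for $u$ and the area formula, almost every $P=(t,x)$ in the slab is \emph{regular}, meaning that $w$ is differentiable there. We identify $P$ with the point of $\Sigma$ above it and write $dP=dt\,dx$.

The \emph{cell} with center $X\in\R^4$, velocity $v\in\R^2$, length $\rho>0$ and size $s>0$ is the map
\[
g(t,x,w)=X+\bigl(\rho t,\ \rho tv+\sqrt{\rho s}\,x,\ \tfrac12\rho t|v|^2+\sqrt{\rho s}\,v\cdot x+sw\bigr).
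\]
Its \emph{angle} is $\sqrt{s/\rho}$. The cells form a subgroup $J\subset G$. We call $g^{-1}\Sigma$ the \emph{view} from $g$. All our definitions are symmetric under rotations of $x$ and under the time reversal $(t,x,w)\mapsto(-t,x,-w)$.

\subsection{Rays}
The \emph{line} through $X\in\Sigma$ with velocity $v$ is $\tau\mapsto X+\tau(1,v,\frac12|v|^2)$. Its \emph{deficits} at distance $\tau>0$ are the height $e^+(\tau)$ of the line above the graph at parameter $\tau$, and the height $e^-(\tau)$ of the graph above the line at parameter $-\tau$. By \eqref{eq:achronal} both are nonnegative and nondecreasing. Set
\[
T^\pm(s)=\sup\{\tau\ge0:\ e^\pm(\tau)\le s\},\qquad \tau^\pm=T^\pm(0).
\]
At a regular point these refer, unless stated otherwise, to the \emph{tangent line}, which has velocity $\nabla_xw$. A \emph{tangent cell} is centered at such a point and has that velocity.

A \emph{ray} is a maximal nondegenerate segment of a line contained in $\Sigma$. By \eqref{eq:achronal}, its interior points are regular and it lies on their tangent line. A family of rays is null if its union has zero volume.

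\begin{lem}\label{lem:rays}
At almost every point interior to a ray, $w(t,\cdot)$ has a second order expansion whose Hessian $H$ is the approximate derivative of the velocity, and $-1/\tau^+\le H\le1/\tau^-$. After flowing along the rays for time $\tau$, the Hessian is $H(1+\tau H)^{-1}$ and the Jacobian is $\cJ=\det(1+\tau H)$. The views from the tangent cells of length one and size $s\to0$ converge to the graph with slab $(-\tau^-,\tau^+)$ and $w=\frac12x\cdot H(1+tH)^{-1}x$.
\end{lem}

A ray \emph{focuses} if the eigenvalues of $H$ are $1/\tau^-$ and $-1/\tau^+$, where $1/\infty=0$. The limit in Lemma \ref{lem:rays} is then, up to a rotation of $x$, one of the graphs
\[
Q_{a,b}:\qquad w=\frac{ax_1^2}{2(1+at)}-\frac{bx_2^2}{2(1-bt)},\qquad -\frac1a<t<\frac1b,\qquad a,b\ge0 .
\]

\subsection{Cyclides}
We use the standard model of Lie sphere geometry \cite{Cecil}. Give $\R^4\times\R^2$ the form $q(X)-\alpha\alpha'$, of signature $(4,2)$. Lift $X$ to the null vector $\hat X=(X,1,q(X))$ and put $X_\infty=(0,0,1)$. Then
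\[
\langle\hat X,\hat X'\rangle=-\tfrac12q(X-X')\qquad\text{and}\qquad\langle\hat X,X_\infty\rangle=-\tfrac12 .
\]
Positive multiples of lifts are called finite and are identified with points of $\R^4$.

A \emph{cyclide} is a set $\cA+\cB$, where $\cA$ and $\cB$ are closed halves of the null cones of two orthogonal subspaces of signature $(2,1)$. Up to scale, $\cA$ and $\cB$ are the two focal conics. Products of vectors in a cyclide are nonpositive. A graph is \emph{cyclidic} if it is a null plane, or if its lift and $X_\infty$ lie in one cyclide. Let $\cC$ be the set of cyclidic graphs.

\begin{lem}\label{lem:cyclides}
\begin{enumerate}
\item[(a)] The set $\cC$ is closed and $G$-invariant. Besides null planes, it consists of \emph{cylinders} and \emph{parabolic} graphs. A cylinder is the union of the future, or of the past, null half-lines normal to a spacelike axis $X_0+\R k$. If $q(k)=1$, it lies in the quadric $q(X-X_0)=q(X-X_0,k)^2$. A parabolic graph lies between two parallel null planes. If these are vertical, it is the image of a rotated $Q_{1,1}$ under a cell.
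\item[(b)] In a cyclidic graph every ray focuses, Lemma \ref{lem:rays} holds at every interior point of a ray, and such points have full measure in every time slice of the slab.
\item[(c)] Suppose the origin is interior to a ray of a nonplanar $\Sigma\in\cC$. The same is true of all nearby cyclidic graphs through the origin, and the velocity and $1/\tau^\pm$ depend continuously on the graph.
\end{enumerate}
\end{lem}

\subsection{Bad cells and sparse graphs}
Fix a small $\eta>0$. It will have to satisfy finitely many conditions, none of which depends on the graph. A cell is \emph{bad} if it is centered on $\Sigma$ and its view has distance more than $\eta$ from $\cC$. Lemma \ref{lem:cyclides}(a) and compactness give the following stability property.
\begin{itemize}
\item[(R)] Given $\eta_1>0$ and a compact $U\subset J$, let $\eta$ be small enough. If the view from $g$ has distance at least $\eta_1$ from $\cC$, then every cell of $gU$ centered on $\Sigma$ is bad.
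\end{itemize}

We count bad cells near a regular point $P$ in three ways. First, let
\[
\beta(P,M)=\iint\one\{\text{the cell at $P$ with velocity $v$, length $M$, size $s$ is bad}\}\,\frac{M\,dv}{s}\frac{ds}{s}.
\]
By (R), if $\beta(P,M)<1$, then all cells centered at $P$ with length in $[M/2,2M]$ have views within $\eta_1$ of $\cC$. Second, let
\[
\beta_\Lambda(P,M)=\bigl(\avg_D\beta(\cdot,M)^{2/3}\bigr)^{3/2},
\]
where $D$ is the disc of radius $\Lambda M$ about $P$ in its time slice. Third, note that $\Sigma$ contains the point at height $s$ above the tangent line, at time $T^-(s)$ before $P$. Let $g_{\rho,s}$ be the cell centered there with the tangent velocity, length $\rho$ and size $s$, and let
\[
\gamma^-(P,M)=\one\{\beta(P,M)<1\}\int_{M/2\le T^-(s)\le4M}\int_0^{4M}\one\{g_{\rho,s}\text{ is bad}\}\,\frac{d\rho}{M}\frac{ds}{s}.
\]
Define $\gamma^+$ by time reversal, and put $\gamma=\gamma^-+\gamma^+$.

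Given a finite end of a ray, let $P_\tau$ be the point of the ray at time distance $\tau$ from it. A ray is \emph{short} if it is bounded and does not span the slab. We call $\Sigma$ \emph{sparse} if it has the following four properties.
\begin{itemize}
\item[(S1)] For a.e.\ $P$ that is not interior to a ray, $\int_0(\beta+\gamma)(P,M)\,dM/M<\infty$.
\item[(S2)] Almost every ray focuses.
\item[(S3)] At both ends of a.e.\ short ray, and for every $\Lambda$,
\[
\int_0\int_{M/2}^M(\beta+\gamma+\beta_\Lambda)(P_\tau,M)\,\frac{d\tau}{M}\frac{dM}{M}<\infty .
\]
\item[(S4)] For a.e.\ half-infinite ray and a.e.\ $\phi>0$, consider the tangent cells at $P_M$ with length $M$ and angle $\phi$. If their views are not all equal, and converge both as $M\to0$ and as $M\to\infty$, then the set of $M$ for which the cell is bad has finite $dM/M$-measure.
\end{itemize}

\begin{lem}\label{lem:nonfocus}
Almost every ray that does not focus has a finite end with the following property, either as $M\to0$ or as $M\to\infty$. One has $\cJ(P_M)/M\to\infty$, and eventually, for each $\tau\in[M/2,M]$, the tangent cells at $P_\tau$ of length $M$ and sufficiently small size are bad. In particular, a graph with no bad cells is sparse.
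\end{lem}

\begin{proof}
By symmetry, suppose that $H<1/\tau^-$. If $\tau^-<\infty$, then $H$ and $1/\cJ$ stay bounded up to the backward end. As $s\to0$ and then $M\to0$, the views approach the graph $w=0$ with slab $(-\tau/M,\infty)$. If $\tau^-=\infty$, then $H$ is negative definite, the forward end is finite, and $\cJ(P_M)\sim M^2$. As $s\to0$ and then $M\to\infty$, the views approach the past light cone of $(\tau/M,0,0)$. These limits form a compact set, which is disjoint from $\cC$ by Lemma \ref{lem:cyclides}(b).
\end{proof}

\section{Rigidity of sparse graphs}\label{sec:rigidity}

\begin{prop}\label{prop:rigid}
Every sparse graph is cyclidic. In particular, every graph outside $\cC$ has a bad cell.
\end{prop}

\begin{proof}
By Lemma \ref{lem:allrays}, almost every point lies on a ray. By Lemma \ref{lem:short}, we may assume that the short rays have positive measure. Lemma \ref{lem:conics} then produces a cyclide, and Lemma \ref{lem:complete} shows that it contains $X_\infty$ and the lift of the graph. The second claim follows from Lemma \ref{lem:nonfocus}.
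\end{proof}

For the rest of this section, $\Sigma$ is sparse.

\subsection{Existence of rays}
We first show that a line which follows the graph very closely, but not exactly, produces bad cells.

\begin{lem}\label{lem:drift}
There are numerical constants $K_0$ and $c_0\in(0,1)$ as follows. Let $P$ be regular, write $T=T^-$, and suppose that
\[
T(s_1)-T(s_0)\ge M/2,\qquad T(s_0/K_0)\ge M/2,\qquad T(K_0s_1)\le4M .
\]
Suppose also that either $\tau^+\ge K_0M$, or $T(2s)-T(s)\le M/K_0$ for all $s\in[s_0/K_0,K_0s_1]$. Then $(\beta+\gamma)(P,M)\ge c_0$.
\end{lem}

\begin{proof}
We may assume $\beta(P,M)<1$. Fix $\lambda\in[1,2)$. For those $j$ with $I_j=[2^j\lambda,2^{j+1}\lambda]\subset[s_0/K_0,K_0s_1]$, let $d_j$ be the increment of $T$ on $I_j$. Given $i$, let $j=j(i)$ maximize $2^{-|i-j|/2}d_j$. Then
\begin{equation}\label{eq:peak}
d_i\le2^{-|i-j|/2}d_j\qquad\text{and}\qquad d_k\le2^{|k-j|/2}d_j\quad\text{for all }k .
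\end{equation}
The indices $i$ for which $I_i$ meets $[s_0,s_1]$ have $\sum d_i\ge M/2$. Those with $|j(i)-i|\ge\frac12\log_2K_0$ contribute $O(K_0^{-1/4}M)$. Call the values $j(i)$ of the remaining ones peaks, discarding any with $d_j=0$. For large $K_0$ the peaks satisfy $\sum d_j\gtrsim M$, and they are far from the ends of the index range. After integrating in $\lambda$, it suffices to show that $g_{\rho,s}$ is bad whenever $j$ is a peak, $s=2^j\lambda$ and $\rho\in[d_j/2,d_j]$.

If this failed for arbitrarily large $K_0$ and small $\eta$, the views would converge to a cyclidic graph. Raise it by one and consider its trace on the plane $x=0$. The trace has $w\ge0$ everywhere and $w\le1$ for $t>0$, since the original line stays between $0$ and $s$ below the graph for a forward time of at least $K_0d_j/4$. By \eqref{eq:peak}, the trace contains points $(-T_i,2^i)$, $i\in\mathbb Z$, with $T_0=0$, $T_1\ge1$ and $|T_i|\lesssim2^{|i|/2}$.

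If the graph lies between parallel null planes, the bound for $t>0$ forces these to be of the form $w=c$. This is impossible, as $w$ is unbounded. So the graph is a cylinder, and the trace satisfies a quadratic equation with leading part $2tw+(k_1t+k_2w)^2$. Letting $t\to\infty$ gives $k_1=0$, and letting $i\to\infty$ gives $k_2=0$. Hence $(t-t_0)(w-w_0)=c$, where $w_0$ is the infimum of $w$ on the trace, namely zero. Thus $-T_i=t_0+c2^{-i}$. The bound as $i\to-\infty$ gives $c=0$, contradicting $T_1\ne T_0$.
\end{proof}

\begin{lem}\label{lem:allrays}
Almost every point of the slab is interior to a ray.
\end{lem}

\begin{proof}
Suppose not. We will choose numerical constants $\eta_2$ and then $\eta_1$. By (S1) and (R), there are $M_0>0$ and a set $F$ of positive measure of regular points, not interior to rays and satisfying (S1), at which all cells of length at most $M_0$ have views within $\eta_1$ of $\cC$. Let $\cQ$ be the compact set of rotated graphs $Q_{a,b}$ with $\max\{a,b\}=1$.

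\emph{Step 1: some cell centered in $F$, of length at most $M_0/2$, has its view within $\eta_2$ of $\cQ$.}
Let $P\in F$ be a density point of $F$ in its time slice. Let $s(M)$ be the infimum of $e^+(M)+e^-(M)$ over all lines through $P$. It is positive and tends to zero with $M$. Take a line that is optimal up to a factor of two, and the cell at $P$ with that velocity, length $M$ and size $s(M)$. The closure $\cK$ of the set of all views normalized in this way, over all graphs, is compact and contains no null plane.

By Lemma \ref{lem:cyclides}(b), each graph in $\cK\cap\cC$ has a cell centered on it at $t=0$ whose view is within $\eta_2/2$ of $\cQ$. Small perturbations of the graph and the center keep the view within $\eta_2$. So for small $\eta_1$, each graph of $\cK$ within $\eta_1$ of $\cC$ has a whole disc of such centers, of definite radius and bounded position, with cells of bounded length. For small $M$ this disc meets the rescaled set $F$.

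\emph{Step 2: iteration.} Here $o(1)$ tends to zero with $\eta_2$. Suppose a graph through the origin is within $\eta_2$ of $Q_{a,b}\in\cQ$ and within $\eta_1$ of $\cC$. Then it has a cell at the origin, with velocity $o(1)$, length $1+o(1)$ and size at most $1/4$, whose view is within $\eta_2$ of some $Q_{a',b'}\in\cQ$ with $|a-a'|+|b-b'|=o(1)$. For cyclidic graphs this follows from Lemma \ref{lem:cyclides}(b),(c), and for small $\eta_1$ the general case follows by compactness. In such a graph, moreover, every line through the origin with velocity $o(1)$ satisfies
\begin{equation}\label{eq:ab}
1/T^-(s)=a+o(1),\qquad1/T^+(s)=b+o(1)\qquad\text{for }1\le s\le2 .
\end{equation}

Starting from Step 1, we obtain cells at one point $P\in F$ with lengths $\rho_i$ and decreasing sizes $\sigma_i$. Their angles decrease geometrically, so in the $i$th view all later velocities are $o(1)$. By \eqref{eq:ab} and the monotonicity of $T^\pm$, we have $\rho_i\le2\rho_0\le M_0$, and the iteration never stops. The velocities converge to $\nabla_xw(P)$, so \eqref{eq:ab} applies to the tangent line in each view. Monotonicity between $\sigma_{i+1}$ and $2\sigma_i$ now gives, for all small $s$,
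\begin{equation}\label{eq:slow}
\frac1{T^\pm(s)}-\frac1{T^\pm(2s)}\le\frac{o(1)}{L(s)},\qquad L=\min\{T^-,T^+\}.
\end{equation}

Since $P$ is not interior to a ray, $L(s)\to0$ as $s\to0$. Given a small $M$, we can therefore choose $s_*$ with $L(s_*)\in[M/2,M]$. By symmetry, say $L(s_*)=T^-(s_*)$. By \eqref{eq:slow}, $T^-$ then climbs to $4M$ in dyadic increments $o(1)M$. For small $\eta_2$, Lemma \ref{lem:drift} applies with $s_0=K_0s_*$ and $T^-(s_1)\in[2M,3M]$. Thus $(\beta+\gamma)(P,M)\ge c_0$ for all small $M$, contradicting (S1).
\end{proof}

\subsection{Graphs without short rays}

\begin{lem}\label{lem:short}
If the short rays form a null family, then $\Sigma$ is cyclidic.
\end{lem}

\begin{proof}
Suppose first that a.e.\ ray spans the slab. By \eqref{eq:achronal}, $w(t,\cdot)$ is then $C^{1,1}$ with bounded Hessian, and by (S2) its Laplacian is constant. It is quadratic by Liouville's theorem, so $\Sigma$ is an image of some $Q_{a,b}$ and is cyclidic.

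Otherwise the slab is unbounded, and so is a.e.\ ray. By \eqref{eq:achronal}, the null plane containing a forward half-line of $\Sigma$ lies below $\Sigma$, and the one containing a backward half-line lies above it. If both kinds occur, all these rays are parallel, so $H=0$, and (S2) makes $\Sigma$ a null plane. We may thus assume that a.e.\ ray is a forward half-line. Then $w$ is a supremum of null planes, and $\Sigma$ is convex. For $t>0$ its blow-down is
\[
w_N=\sup_{v\in N}\bigl(v\cdot x-\tfrac12t|v|^2\bigr),
\]
where $N$ is the essential range of the velocity.

By (S2), $\cJ$ is proportional to $\tau^-$ along each ray. Pushing points forward along the rays gives $|\{\tau^-<\lambda\}\cap B_R|\lesssim\lambda^2R$ for $\lambda<R$, with a constant depending only on the velocities in the ball $B_R$. This bound passes to interior blow-ups and to the blow-down. It fails near the crease of a maximum of two null planes, so no iterated limit has such a crease.

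Consider a point where $w$ or $w_N$ is not differentiable. Its blow-up is $w_{N'}$, with $N'\subset N$ compact and not a single point. Let $S$ be the boundary of the smallest disc containing $N'$, with center $v_*$. A second blow-up at $(-1,-v_*)$ gives $w_{N'\cap S}$, and $N'\cap S$ has at least two points. An omitted arc of $S$ would produce a crease. Hence $S\subset N'$.

If $w$ were differentiable throughout the slab, the integral curves of $\dot x=\nabla_xw$ would be straight by \eqref{eq:achronal}, and every ray would span the slab. So there is a singular point, and with it a circle $S\subset N$. If $N=S$, then $w$ is the supremum of the supporting planes through that point, which is a cylinder; (S2) excludes truncation at a finite $t_-$.

Suppose $N\ne S$. Then some $v_0\in N$ has $0<\dist(v_0,S)\le\operatorname{radius}(S)$. Indeed, otherwise $S$ and $N\setminus S$ have a closest pair of points. At time one, $w_N$ is singular at their midpoint, so $N$ contains the circle having that pair as a diameter, a contradiction.

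Take $\phi$ between $\frac12\dist(v_0,S)$ and $\dist(v_0,S)$. A positive measure of rays have velocity within $\frac12\dist(v_0,S)$ of $v_0$. By convexity, their views in (S4) converge as $M\to0$ and as $M\to\infty$. The second limit contains forward half-lines from $(-1,0,0)$ with velocity $0$, and with all velocities on a circle of radius at least one at distance between $\frac12$ and $3$ from $0$. Allowing the circle to be a straight line, such graphs form a compact set. It is disjoint from $\cC$, because the forward half-lines of a cyclidic graph have their velocities on a single circle or line. So the cells are bad for all large $M$.

By (S4), $\Sigma$ is a cone about the end of a.e.\ such ray. These ends do not all coincide, since that would give $H=1/\tau^-$. A cone about two points is translation invariant, and this confines $N$ to a circle or a line. This contradiction finishes the proof.
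\end{proof}

\subsection{The ends of short rays}

\begin{lem}\label{lem:conics}
Suppose the short rays have positive measure. Then there is a cyclide $\cA+\cB$ such that a positive measure of pairs in $\cA\times\cB$ are the backward and forward ends of short rays satisfying (S3).
\end{lem}

\begin{proof}
Choose a time slice, say $t=0$, and in it a compact set $F$ of positive area consisting of points on focusing short rays with $\tau^+/\tau^-\in[\frac12,2]$. Shrinking $F$, we may assume that (S3) holds, with the integrals of $\beta+\gamma$ converging uniformly, and that the velocity is the restriction of a $C^1$ map $V$ with $DV=H$ on $F$ \cite[3.1.16]{Federer}. Normalize so that $0\in F$ is a density point, $V(0)=0$ and $DV(0)=\operatorname{diag}(1,-b)$. In this proof $o(1)$ refers to the limit $\phi\to0$.

\emph{Step 1: rays from two columns share their backward ends.}
Consider columns $\{\alpha\}\times[-2\phi,2\phi]$ with $\alpha\in[-\phi,3\phi]$. All but a fraction $o(1)$ of them are \emph{full}, in the sense that $F$ omits only $o(\phi)$ of their length. Take full columns $\alpha\in[2\phi,3\phi]$ and $\alpha'\in[-\phi,\phi]$. By the implicit function theorem, applied after rescaling by $\phi$, the equation
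\[
(\alpha,z)+tV(\alpha,z)=(\alpha',z')+tV(\alpha',z')
\]
has a $C^1$ solution $t(z),z'(z)$ for $|z|\le\phi$, with
\[
t=-1+o(1),\qquad z'=z+o(\phi),\qquad \phi\,\frac{dt}{dz}=o(1),\qquad\frac{dz'}{dz}=1+o(1).
\]
If both points lie in $F$, let $\rho(z)=o(1)$ be the larger of the distances from $t(z)$ to the times at which the two rays begin. If $\rho(z)=0$, the rays have the same backward end, by \eqref{eq:achronal}. We claim that $|\{\rho>0\}|\le\phi/10$ for small $\phi$.

Suppose not. For a dyadic interval $I\subset[-\phi,\phi]$ let $Z(I)=\{z\in I:0<\phi\rho(z)\le|I|\}$, and call $I$ light if $|Z(I)|<|I|/20$. For $\rho(z)>0$ let $I(z)$ be the smallest dyadic interval with $z\in Z(I(z))$. If every $I(z)$ were light, summing over the maximal light intervals would give $|\{\rho>0\}|\le\phi/10$. So some $I(z_1)$ is not light, and there is $z_2$ with
\[
\rho(z_2)\le2\rho(z_1)\qquad\text{and}\qquad|z_1-z_2|\sim\phi\rho(z_1).
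\]

Take the cell of length $\rho(z_1)$ and angle $\phi$, centered at time $t(z_1)$ on the line through $(\alpha,z_1)$ and having its velocity. Up to $o(1)$, the view contains four half-lines over $t\ge2$, one of them on the $t$-axis. They have velocities $0$ and $(-\kappa,0)$, and each velocity occurs with extensions passing over $(t,x)=(0,0)$ and over $(0,(0,\zeta))$. Here $\kappa\sim|\zeta|\sim1$. Such graphs form a compact set. Its only cyclidic member is the cylinder $w=x_1^2/2t$, $t>0$. Indeed, two distinct velocities of half-lines force a cylinder, and each parallel pair determines a plane containing the projection of its axis.

In this view, one of the two rays belonging to $z_1$ begins at $t=\pm1$. By the uniform convergence in (S3), it has a point $P_\tau$ with $(\beta+\gamma)(P_\tau,M)<c_0$, where $M\in[\frac12,1]$ and $\tau\in[M/2,M]$ in the units of the cell. By (R), the view is as close to the cylinder as we wish if $\eta$ is small. So the ray begins at $t=1$, and at $P_\tau$ we have
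\[
T^-(0)=\tau,\qquad|T^-(s)-\tau-1|\le\tfrac14\quad\text{for }1\le s\le K_0,\qquad\tau^+\ge K_0 .
\]
Lemma \ref{lem:drift}, with $s_1=1$ and $s_0$ small, gives a contradiction. This proves the claim.

\emph{Step 2: the ends lie on conics.}
Fix $\alpha$ and one value of $\alpha'$. The common ends form a subset $\Gamma^-$ of a Lipschitz curve. Applying Step 1 to all other full columns $\alpha'$, we see that at least three quarters of the points of $[-\phi,\phi]^2$ lie on rays beginning in $\Gamma^-$. Using rows, we find a similar set $\Gamma^+$ of forward ends. A ray's intersection with the slice is a Lipschitz function of its ends. So the set $\cE\subset\Gamma^-\times\Gamma^+$ of pairs joined by a ray through $F$ has positive product measure.

By Fubini's theorem there are three distinct points of $\Gamma^+$ whose set $Z\subset\Gamma^-$ of common neighbors carries a positive measure of $\cE$. The three points are pairwise spacelike, being ends of different rays from one point. Their lifts therefore span a subspace $W$ of signature $(2,1)$, and $Z$ lifts into $W^\perp$. For a.e.\ pair in $\cE$ starting in $Z$, the second point has three neighbors in $Z$, and so lifts into $W$. Products of lifts of points of $\Sigma$ are nonpositive, so each of the two families lies in a single half-cone.
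\end{proof}

\subsection{Completeness of the conics}

\begin{lem}\label{lem:complete}
The cyclide of Lemma \ref{lem:conics} contains $X_\infty$ and the lift of $\Sigma$.
\end{lem}

\begin{proof}
Let $\cB'$ be the closed set of vectors of $\cB$ having nonpositive product with $X_\infty$ and with the lift of $\Sigma$. We show that $\cB'=\cB$. The same then holds for $\cA$ by time reversal. This suffices: a vector having nonpositive products with $\cA\cup\cB$ has its two components in the convex hulls of $\cA$ and $\cB$, and if the vector is null, so are both components.

Suppose $\cB'\ne\cB$. Parametrize a finite arc of $\cA$ by $a(z)$, with $q(a')=1$. By Fubini's theorem there are $b_*\in\cB'$ and a compact set $Z$ of positive measure such that, for $z\in Z$, the segment from $a(z)$ to $b_*$ is a ray $R_z$ satisfying (S3). A component of $\cB\setminus\cB'$ has two endpoints, which we may assume differ from $b_*$. After shrinking $Z$, one of them, $b(0)$, is seen from each $a(z)$ in a nonvertical direction. Parametrize $\cB$ smoothly so that $b(\theta)\notin\cB'$ for small $\theta>0$.

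Let $\ell_{z,\theta}$ be the forward line from $a(z)$ toward $b(\theta)$, with deficit $e_{z,\theta}$ and inverse deficit $T_{z,\theta}$. An initial segment of $\ell_{z,0}$ lies in $\Sigma$, so \eqref{eq:achronal} gives
\begin{equation}\label{eq:upper}
e_{z,\theta}(\tau)\lesssim\theta^2\tau\qquad\text{for small }\tau .
\end{equation}
On the other hand, $e_{z,\theta}(\tau)>0$ for all $\tau>0$, for a.e.\ $z\in Z$ and a.e.\ small $\theta>0$. Otherwise these lines would carry a positive measure of rays. Lines with the same $z$ are concurrent at $a(z)$. Lines with the same $\theta$ are concurrent at the point $\pm b(\theta)$, or parallel if that point is at infinity. This determines both eigenvalues of $H$, and by (S2) the rays would extend all the way to $b(\theta)$. Then $b(\theta)\in\cB'$, which is false.

\emph{Step 1: many doubling scales.}
Fix a small $\theta_1$. Choose $\cE\subset Z\times[\theta_1,2\theta_1]$, of at least half the measure, on which $T_{z,\theta}(s)\to0$ uniformly as $s\to0$ and $Z$ has density one at $z$ uniformly. Fix a small $\rho_1$ and a large $n$. A \emph{step} of $(z,\theta)$ is a pair of dyadic numbers $\rho\in[2^{-n-1},\rho_1]$ and $s\in[2^{-n},1)$ with
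\[
e_{z,\theta}(\rho)\le s\qquad\text{and}\qquad e_{z,\theta}(16\rho)\ge2s .
\]
By \eqref{eq:upper}, $T_{z,\theta}(s)\ge s$ for small $s$. So the ratio $T_{z,\theta}(2s)/T_{z,\theta}(s)$ exceeds $4$ for at most $n/2+O(1)$ of the sizes. For large $n$, each point of $\cE$ thus has at least $n/3$ steps.

To a step we attach the cell centered at $a(z)$ with the velocity of $\ell_{z,\theta}$, length $\rho$ and size $s$. Its angle is $O(\theta_1)$ by \eqref{eq:upper}. In its view, after a rotation, $a(z+\sqrt{\rho s}\,\zeta)$ has coordinates $t=O(\theta_1)$, $x=(0,\zeta)+O(\rho)$ and $w=O(\rho)$ for bounded $\zeta$. The velocity of $R_z$ differs from that of the cell by a fixed amount, so by \eqref{eq:achronal} the view has $w\to+\infty$ on $t<0$ as $\theta_1\to0$. Hence, for small $\theta_1$ and $\rho_1$, the view is as close as we wish to the compact set of graphs that have $t_-=0$, contain the $x_2$-axis, and satisfy
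\[
w(t,0)\ge-1\ \text{ for }t<1,\qquad w(t,0)\le-2\ \text{ for }t>16 .
\]
These graphs satisfy $w\le x_1^2/2t$ for $t>0$. A cylinder among them would be $w=x_1^2/2t-c$, which the last display excludes. By Lemma \ref{lem:cyclides}(a), the cyclidic ones are therefore of the form
\begin{equation}\label{eq:model}
w=\frac{x_1^2}{2t}-c-\frac{(x_2-\zeta_0)^2}{2(L-t)},\qquad0\le c\le1,\quad1\le L\le31,\quad\zeta_0^2\le60 .
\end{equation}

\emph{Step 2: few steps look cyclidic.}
Let $K$ be a large numerical constant. Call a step \emph{ordinary} if its view is within $\eta_1$ of $\cC$, where $\eta_1$ is small depending on $K$. Put $r=\sqrt{\rho s}$. By \eqref{eq:model}, an ordinary step of $(z,\theta)$ satisfies
\[
1+\frac{e_{z',\theta}(\rho/2)}{s}\sim1+\frac{|z'-z|^2}{r^2}\qquad\text{for }z'\in Z,\ |z'-z|\le2Kr,
\]
with numerical constants. Fix $\theta$ and $\rho$. Let $Z_s$ be the set of $z$ with $(z,\theta)\in\cE$ for which $(\rho,s)$ is an ordinary step, and let $Z'_s=\{z'\in Z:e_{z',\theta}(\rho/2)\sim K^2s\}$. An interval of radius $2Kr$ about a point of $Z_s$ meets $Z_s$ in measure $O(r)$, and meets $Z'_s$ in measure at least $Kr$. Hence $|Z_s|\lesssim|Z'_s|/K$. The sets $Z'_s$ have bounded overlap, so $\sum_s|Z_s|\lesssim|Z|/K$.

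Let $N_\rho(z,\theta)\le n$ count the steps of length $\rho$ that are not ordinary. There are at most $n$ lengths, so for large $K$ we obtain
\begin{equation}\label{eq:many}
\sum_\rho\int_\cE N_\rho\,dz\,d\theta\ge\tfrac14n|\cE| .
\end{equation}

\emph{Step 3: contradiction.} Constants may now depend on everything but $n$. By (R), $\beta(P,M)\gtrsim N_\rho(z,\theta)$ whenever $M\in[\rho/2,\rho]$ and $P$ lies below the point of $\ell_{z,\theta}$ at a distance in $[\rho/8,\rho]$ from $a(z)$. Take $z_*\in Z$, $M\in[\rho/2,3\rho/4]$ and $\tau\in[M/2,M]$, and let $P_\tau$ lie on $R_{z_*}$. The lines with $|z-z_*|\le c\rho$ cross the slice of $P_\tau$ at such distances, and within $\Lambda M$ of $P_\tau$ for a fixed $\Lambda$. The crossing map $(z,\theta)\mapsto x$ is injective with Jacobian comparable to $\rho$. Therefore
\[
\beta_\Lambda(P_\tau,M)\gtrsim\Bigl(\frac1\rho\int_{\cE\cap\{|z-z_*|\le c\rho\}}N_\rho^{2/3}\,dz\,d\theta\Bigr)^{3/2}.
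\]
The value of $\Lambda$ depends only on the cyclide, $b_*$ and the arc containing $Z$. So we may assume from the start that the integrals in (S3), taken over $M\le\rho_1$, are bounded on $Z$. Integrate over $z_*\in Z$, and use Jensen's inequality and the uniform density of $Z$. With $N_\rho\le n$ and \eqref{eq:many}, this gives
\[
1\gtrsim\sum_\rho\Bigl(\int_\cE N_\rho^{2/3}\Bigr)^{3/2}\ge n^{-1/2}\sum_\rho\Bigl(\int_\cE N_\rho\Bigr)^{3/2}\gtrsim n^{1/2},
\]
which is false for large $n$.
\end{proof}

\section{Mass transport}\label{sec:transport}

\begin{prop}\label{prop:nomeasure}
Let $\M$ be a Radon measure on $\cS\setminus\cC$ such that
\begin{equation}\label{eq:invariant}
\int f(g^{-1}\Sigma)\,d\M=\rho(g)s(g)^2\int f(\Sigma)\,d\M
\end{equation}
for all cells $g$ and all $f\ge0$. Then $\M=0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sparse} almost every graph is sparse, hence cyclidic by Proposition \ref{prop:rigid}.
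\end{proof}

For the rest of this section we fix such an $\M$. A family of measures $\nu_\Sigma$ on $J$, or on $J\times J$, is \emph{covariant} if $\nu_{g\Sigma}=s(g)\,g_*\nu_\Sigma$ for all $g\in J$. The measure $M^{-3}dP\,dM$ scales in this way. A right Haar measure on $J$ is $d_rg=dX\,dv\,\frac{d\rho}{\rho}\frac{ds}{s}$, and its image under inversion is $d_lg=\rho^{-1}s^{-3}d_rg$. Fix $\chi\in C_c(J)$ with $\chi\ge0$ and $\int\chi\,d_rg=1$. The \emph{intensity} of a covariant measure on $J$ is $\iint\chi\,d\nu_\Sigma\,d\M$.

\begin{lem}\label{lem:mtp}
The two marginals of a covariant measure on $J\times J$ have the same intensity. A covariant measure of finite intensity is locally finite for a.e.\ $\Sigma$. A covariant measure carried by bad cells has finite intensity if $\int\chi\,d\nu_\Sigma$ is bounded uniformly in $\Sigma$.
\end{lem}

\begin{proof}
Let $\pi$ be covariant on $J\times J$ and put $\bar\pi=\int\pi_\Sigma\,d\M$. By \eqref{eq:invariant}, for each $k\in J$,
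\[
\int f(g,h)\,d\bar\pi=\rho(k)s(k)^3\int f(kg,kh)\,d\bar\pi .
\]
Hence, for any two normalized functions $\chi$ and $\chi'$,
\[
\int\chi(g)\,d\bar\pi=\iint\chi(g)\chi'(k^{-1}h)\,d\bar\pi\,d_lk=\iint\chi(kg)\chi'(h)\,d\bar\pi\,d_rk=\int\chi'(h)\,d\bar\pi .
\]
This proves the first claim. Applied to a measure on the diagonal, it shows that the intensity does not depend on $\chi$, which gives the second. For the third, the graphs with a bad cell in the support of $\chi$ lie in a compact subset of $\cS\setminus\cC$.
\end{proof}

\begin{lem}\label{lem:finite}
Let $\sigma(P,M)>0$ and $\Lambda(P,M)>0$ be assigned $J$-equivariantly to a set of pairs $(P,M)$, transforming as a size and as an angle. Send $(P,M)$ to the tangent cell of length $M$ and size $\sigma$. The image of $(\beta+\gamma+\beta_\Lambda)M^{-3}dP\,dM$ has finite intensity.
\end{lem}

\begin{proof}
Each of the three functions is bounded by an integral over bad cells. This defines a covariant measure on pairs of cells, and by Lemma \ref{lem:mtp} it suffices to bound uniformly the mass received by the cells in $U=\operatorname{supp}\chi$. For $\beta$ this is immediate.

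\emph{The function $\gamma^-$.} The mass received is at most a multiple of $\int_c^\infty M^{-4}|F_M|\,dM$, where $F_M$ is the set of $P$ that contribute at length $M$. Let $M$ be large. Each $P=(t,x)\in F_M$ satisfies
\[
t\sim M,\qquad|x|\lesssim M,\qquad w(P)=\frac{|x|^2}{2t}+O(1),\qquad\beta(P,M)<1,
\]
and $\Sigma$ passes within $O(1)$ of the origin. We claim that there is $K$ such that, for $K\sqrt M\le d\le M$, each disc of radius $d$ about a point $P\in F_M$ in its slice contains a disc of radius $d/K$ that misses $F_M$. If not, take the cell at $P$ with velocity $x/t$, length $M$ and size $d^2/M$, and let $K\to\infty$. The limit of the views contains a point $(-T,0,0)$ with $T\in[\frac12,4]$, and its light cone up to the unit disc at $t=0$. Such graphs form a compact set, disjoint from $\cC$ by Lemma \ref{lem:cyclides}(b). This contradicts $\beta(P,M)<1$. The slices of $F_M$ are thus porous at all scales from $K\sqrt M$ to $M$. Hence $|F_M|\lesssim M^{3-\kappa}$ for some $\kappa>0$, and the integral converges. The function $\gamma^+$ is symmetric.

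\emph{The function $\beta_\Lambda$.} Fix $M$ and a slice. Let $D_x$ be the disc attached to the point $x$, with radius $r(x)$, and set
\[
m(x',r)=\int_{r(x)\le r}\frac{\one_{D_x}(x')}{|D_x|}\,dx .
\]
If $\psi\ge0$ is supported in $D_x$, then $\int\psi\,m(\cdot,r(x))$ is at most the integral over $2D_x$ of the Hardy--Littlewood maximal function of $\psi$. By duality, $\avg_{D_x}m(\cdot,r(x))^3\lesssim1$. H\"older's inequality then gives
\[
\beta_\Lambda(x)\lesssim\avg_{D_x}\frac{\beta}{(1+m(\cdot,r(x)))^{3/2}} .
\]
After integrating in $x$, the total weight given to a point $x'$ is at most $\int_0^\infty(1+m)^{-3/2}dm=2$. So the mass received is at most a multiple of that for $\beta$.
\end{proof}

\begin{lem}\label{lem:sparse}
Almost every graph is sparse.
\end{lem}

\begin{proof}
(S1). If $P$ is regular and not interior to a ray, put $\sigma(P,M)=e^+(M)+e^-(M)$. This is positive and finite when $M$ is less than the time from $P$ to the ends of the slab. For $M<L$ in this range, send mass
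\[
(\beta+\gamma)(P,M)\,\frac{dM}{M}\,\frac{dP\,dL}{L^3}
\]
from the cell of $(P,L)$ to the cell of $(P,M)$. The second marginal has finite intensity by Lemma \ref{lem:finite}. So the first is a.s.\ locally finite, which is (S1).

(S2). Give the tangent cells at points $P_\tau$, with length $M\in[\tau,2\tau]$ and size $s$, the measure $M^{-3}dP\,dM\,ds/s$. Map such a cell to the tangent cell at $P_{\kappa\tau}$ with length $\kappa M$ and size $\kappa's$, whenever that point exists. By Lemma \ref{lem:mtp}, the measure with density
\[
\frac{\cJ(P_{\kappa\tau})}{\kappa\,\cJ(P_\tau)}\,\one\{\text{the image cell is bad}\}
\]
has intensity bounded independently of $\kappa$ and $\kappa'$. Let $\kappa'\to0$, and then $\kappa\to0$ or $\kappa\to\infty$. By Lemma \ref{lem:nonfocus} and Fatou's lemma, the rays that do not focus form a null family.

(S3). Let a short ray last for time $L$. One of its ends lies at distance $d>0$ from the corresponding end of the slab; take the backward end if there is a choice. Let $\sigma$ be the deficit at time $\min\{L,d/2\}$ beyond that end. It is positive and finite. Assign to all points of the ray this size and the angle $\Lambda=k\sqrt{\sigma/L}$, with $k\in\mathbb N$. By (S2) we can write $dP=L^{-1}\tau^-\tau^+\,d\tau\,d\lambda$, where $\lambda$ is a measure on rays that scales as a size. For $M<L/2$ and $\tau\in[M/2,M]$, send mass
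\[
(\beta+\gamma+\beta_\Lambda)(P_\tau,M)\,\frac{d\tau}{M}\frac{dM}{M}\,d\lambda
\]
from the tangent cell at the midpoint, of length $L$ and size $\sigma$, to the cell of $(P_\tau,M)$. Since $d\tau\,d\lambda\lesssim dP/M$, Lemma \ref{lem:finite} bounds the second marginal. Local finiteness of the first marginal, for all $k$, gives (S3).

(S4). On half-infinite rays, $dP=\tau\,d\tau\,d\lambda$. Under the hypothesis of (S4), the views visit some member of a fixed countable basis of $\cS$ on a nonempty set of $M$ that is bounded away from $0$ and $\infty$. Take the first such member, and let $M_0$ be the supremum of that set. Send mass $d\lambda\,\frac{d\phi}{\phi}\frac{dM}{M}$ from the cell at $M_0$ to the cell at $M$ whenever the latter is bad. The second marginal is uniformly locally bounded, and Lemma \ref{lem:mtp} gives (S4).
\end{proof}

\section{The ansatz-free lower bound}\label{sec:energy}

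A \emph{wall} is the maximum or the minimum of two distinct linear functions with unit gradients.

\begin{prop}\label{prop:local}
There is $\delta_0>0$ such that no wall, and no linear function of slope less than one, is a uniform limit on $B_3$ of functions $u_j$ with $\eps_j\to0$ and $E_{\eps_j}(u_j;B_3)\le\eps_j^{1-\delta_0}$.
\end{prop}

\begin{proof}
Otherwise Lemma \ref{lem:measure} would contradict Proposition \ref{prop:nomeasure}.
\end{proof}

\subsection{Counting cells}
By density we may take $u$ smooth. Write $E=E_\eps(u;B_3)$.

\begin{lem}\label{lem:flow}
Let $E\le1$. There is a $1$-Lipschitz $\tilde u:\R^3\to\R$ with $|u-\tilde u|\lesssim\eps^{1/16}$ on $B_2$. For a numerical constant $C$ and $C\eps^{1/16}\le s\le\ell\le\frac14$,
\[
\bigl|\{y\in B_{3/2}:\ \osc_{B_\ell(y)}\tilde u\le2\ell-s\}\bigr|\lesssim\ell^2E/\eps .
\]
\end{lem}

\begin{proof}
We have $\|(|\nabla u|-1)_+\|_{L^4}\le\eps^{1/4}$. By H\"older's and Morrey's inequalities, the mollification of $u$ at scale $\eps^{1/4}$ has Lipschitz constant at most $1+O(\eps^{1/16})$ on $B_2$, and differs from $u$ there by $O(\eps^{1/16})$. Rescaling its values about its mean and extending gives $\tilde u$.

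For $y$ in the set to be estimated we may assume, replacing $u$ by $-u$ if necessary, that $\max_{B_\ell(y)}\tilde u\le\tilde u(y)+\ell-s/2$. Follow the flow of $\nabla u$ from $y$. Stop when the time integral of $|\Delta u|$ reaches $1$, or that of $|1-|\nabla u|^2|$ reaches $s/8$. If this did not happen by time $\ell$, then $u$ would gain at least $\ell-s/8$ along a path of length at most $\ell+s/8$, which is impossible. So by the Cauchy--Schwarz inequality,
\[
1\le\ell\int\Bigl((\Delta u)^2+\frac{64}{s^2}\bigl(1-|\nabla u|^2\bigr)^2\Bigr)\,dt
\]
along the stopped path. Until the stopping time, the Jacobian of the flow is at least $1/e$. Integrating over $y$ and using $s\ge\eps$ gives the claim.
\end{proof}

Each $h\in G$ has a center $X=(y,u)$ and a linear part $h'=R_1D_{\ell,s}R_2$. Here $R_1,R_2$ are rotations of $\R^3$, and $D_{\ell,s}$ is the linear cell with zero velocity, length $\ell$ and size $s\le\ell$. The numbers $\ell$ and $s$ are the extreme singular values of $h'$. Let $e_w$ be the vertical unit vector, and define
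\[
dh=\frac{dX}{(\ell s)^2}\,\frac{(\ell-s)^2}{\ell s}\,dR_1\,dR_2\,\frac{d\ell}{\ell}\frac{ds}{s},\qquad d\mu=\frac{\ell s}{|h'e_w|}\,dh .
\]
The first is a left Haar measure. Replacing $f(h)$ by $f(hg)$, for a cell $g$, multiplies $\int f\,dh$ by $(\rho(g)s(g))^2$. Since $g'e_w=s(g)e_w$, it follows that
\begin{equation}\label{eq:mu}
\int f(hg)\,d\mu(h)=\rho(g)s(g)^2\int f\,d\mu .
\end{equation}

\begin{lem}\label{lem:count}
Let $\Sigma$ be the graph of $\tilde u$ and let $\cK\subset\cS\setminus\cC$ be compact. Consider the $h$ with $h^{-1}\Sigma\in\cK$ and with $\ell$ and $|y|$ bounded. Their $\mu$-measure per unit of $\frac{d\ell}{\ell}\frac{ds}{s}$ is $\lesssim_\cK\ell^{-2}\log(2\ell/s)$. If also $|y|\le\frac54$, $\ell\le c_\cK$ and $s\ge C_\cK\eps^{1/16}$, it is $\lesssim_\cK(E/\eps)\log(2\ell/s)$.
\end{lem}

\begin{proof}
We may take $\cK$ to be rotation invariant, so that the condition does not involve $R_2$. Constants depend on $\cK$. Since $\cK$ contains no vertical plane, each of its graphs has $|w|\le C$ on the double of a cube in $(t,x)$-space of definite size and bounded position. A graph containing a complete null line is a null plane. So, by compactness, no point above this cube has both a future and a past null segment of length $C$ staying within $c$ of the graph.

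Transform back by $h$. We obtain a set of points $y'$ of volume $\gtrsim\ell^2s$, within $O(\ell)$ of $y$, and contained in
\[
F=\{y':\ \osc_{B_{C\ell}(y')}\tilde u\le2C\ell-cs\}.
\]
At each of them, the direction $n=R_1e_3$ satisfies $\tilde u(y'+c\ell n)-\tilde u(y'-c\ell n)\ge2c\ell-Cs$. By the Lipschitz bound, two directions with this property at the same point differ by $O(\sqrt{s/\ell})$. Given $y'$ and $R_1$, the center $X$ ranges over a volume $O(\ell^2s^2)$. By Fubini's theorem, the admissible pairs $(X,R_1)$ have measure
\[
\lesssim\frac{|F|}{\ell^2s}\cdot\frac s\ell\cdot\ell^2s^2 ,
\]
where only the relevant bounded part of $F$ is counted. The average of $\ell s/|h'e_w|$ over $R_2$ is $\lesssim s\log(2\ell/s)$. Altogether, the measure in question is $\lesssim\ell^{-2}|F|\log(2\ell/s)$. Now use either $|F|\lesssim1$ or Lemma \ref{lem:flow}.
\end{proof}

\subsection{Construction of an invariant measure}

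\begin{lem}\label{lem:measure}
If Proposition \ref{prop:local} is false, there is a nonzero Radon measure on $\cS\setminus\cC$ satisfying \eqref{eq:invariant}.
\end{lem}

\begin{proof}
Every wall or linear function in Proposition \ref{prop:local} is a $G$-image of one of the three models $0$ and $\pm|y_3|$, which are not cyclidic. Choose $f_0\in C_c(\cS\setminus\cC)$, with $f_0\ge0$, equal to one near these models and near all graphs through the origin at distance at least $\eta$ from $\cC$. By Proposition \ref{prop:rigid}, every $f\in C_c(\cS\setminus\cC)$ is dominated by a finite sum of functions $f_0(g^{-1}\cdot)$ with $g\in J$.

Fix $n>40$ and a sequence violating Proposition \ref{prop:local} with $\delta_0=1/n$. For a member of this sequence let $\Sigma$ be the graph of $\tilde u$, and put
\[
\alpha=\frac{40}{n},\qquad\sigma=\eps^{1/20},\qquad\omega(h)=(1-|y|)_+^3\,(s^\alpha-\sigma^\alpha)_+\,\one\{\ell\le1\}.
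\]
Set $I(f)=\int f(h^{-1}\Sigma)\,\omega(h)\,d\mu(h)$. It is finite by Lemma \ref{lem:count}.

First, $I(f_0)\to\infty$ along the sequence. Indeed, for each small dyadic $\lambda$, the limit function coincides with a fixed image of its model near each of $\gtrsim\lambda^{-2}$ points that are $\lambda$-separated. The corresponding $h$ with $\ell\sim s\sim\lambda$ have $\mu$-measure $\gtrsim\lambda^{-1}$. Since $\sum_\lambda\lambda^{\alpha-1}=\infty$, Fatou's lemma applies.

Second, let $g$ range over a compact subset of $J$. Replacing $h$ by $hg^{-1}$ changes $\ell$ and $s$ by bounded factors, and moves $y$ by $O(\ell)$. Young's inequality therefore gives, for any fixed small $c>0$,
\[
|\omega(hg^{-1})-\omega(h)|\le C\alpha\,\omega(h)+C_\alpha\ell^3s^\alpha\one\{\ell+|y|\le C\}+C\sigma^\alpha\one\{s\ge\sigma/C,\ \ell\le c,\ |y|\le\tfrac54\}.
\]
Integrate over the $h$ with $h^{-1}\Sigma$ in a compact subset of $\cS\setminus\cC$. By Lemma \ref{lem:count}, the second term contributes a bounded amount as $\eps\to0$. The third contributes $O(\eps^{2/n}\eps^{-1/n}\log^3(1/\eps))$, which tends to zero. Both are negligible compared with $I(f_0)$.

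For each $n$, take a sufficiently late member of the sequence and put $\M_n(f)=I(f)/I(f_0)$. By \eqref{eq:mu} and a diagonal choice, for all $g\in J$ and all nonnegative $f\in C_c(\cS\setminus\cC)$,
\[
\M_n\bigl(f(g^{-1}\cdot)\bigr)=\rho(g)s(g)^2\bigl(1+O_g(1/n)\bigr)\M_n(f)+o(1)\qquad\text{as }n\to\infty .
\]
Taking $f=f_0$ shows that the $\M_n$ are bounded on compact sets. Any vague limit satisfies \eqref{eq:invariant} and has $\int f_0\,d\M=1$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:rays}}
Fix rational times $t_1<t_2$ and let $t_0\in(t_1,t_2)$. Let $F$ be the set of $x$ such that $(t_0,x)$ lies on a ray covering $[t_1,t_2]$, and let $v(x)$ be its velocity. By \eqref{eq:achronal}, for $x\in F$ and all $x'$,
\[
-\frac{|x'-x|^2}{2(t_2-t_0)}\le w(t_0,x')-w(t_0,x)-v(x)\cdot(x'-x)\le\frac{|x'-x|^2}{2(t_0-t_1)} .
\]
So $v$ is Lipschitz on $F$, and by Whitney's extension theorem $w(t_0,\cdot)$ agrees to first order on $F$ with a $C^{1,1}$ function. At density points of $F$ where that function is twice differentiable, the display shows that $w(t_0,\cdot)$ has the same second order expansion. Varying $t_1$ and $t_2$ gives the bounds on $H$.

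The map $x\mapsto x+\tau v(x)$ is bi-Lipschitz onto the corresponding set at time $t_0+\tau\in(t_1,t_2)$. The chain rule and the area formula give the evolution of $H$ and the Jacobian. In the views of size $s\to0$, the rays through $F$ become dense in the stated quadratic graph. Beyond an end of the ray the deficit is positive and is divided by $s$, so the limit is infinite there. \qed

\subsection{Proof of Lemma \ref{lem:cyclides}}
The isometries of $\R^{4,2}$ that preserve the direction of $X_\infty$ are those induced by similarities of Minkowski space. This gives the invariance. If $X_\infty\in\cA$, the finite points of $\cA$ form a spacelike line, $\cB$ consists of the directions of its null normals, and the graph is a cylinder. The case $X_\infty\in\cB$ is the same.

Otherwise $X_\infty=A+B$ with nonzero $A\in\cA$ and $B\in\cB$. Then $A=(k,0,\ast)$ and $B=(-k,0,\ast)$ with $k$ null, and the inequalities $\langle\hat X,A\rangle\le0$ and $\langle\hat X,B\rangle\le0$ confine the graph between parallel null planes. By Witt's theorem, all such configurations are similar. One of them is $Q_{1,1}$, whose conics are $(-1,0,2z,-z^2)$ and $(1,2z,0,z^2)$. Its reflection symmetries allow the similarity to be taken in $G$. An element of $G$ preserving the vertical direction is a cell composed with a rotation of $x$.

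For closedness, let $N_j$ be the reflections that are $+1$ on $\cA_j$ and $-1$ on $\cB_j$, for a convergent sequence of nonplanar cyclidic graphs. If the $N_j$ are bounded, a subsequence of the half-cones converges, and the limit is cyclidic. Otherwise $N_j/|N_j|\to N$ along a subsequence, where $N\ne0$ is self-adjoint and $N^2=0$. Its range is isotropic, so the zero set of $\langle\cdot,N\cdot\rangle$ lies in $A^\perp\cup B^\perp$ for some $A,B$ spanning an isotropic plane.

Identify the null directions with $S^3\times S^1$. Since its products are nonpositive, each cyclide is the graph of a $1$-Lipschitz map $S^3\to S^1$. A subsequence converges to a topological $3$-sphere in $A^\perp\cup B^\perp$, containing $X_\infty$ and the lift of the limit graph. The null directions in $A^\perp\cap B^\perp$ form a circle, which cannot disconnect this sphere. So the sphere lies in $A^\perp$, say. Since $X_\infty\in A^\perp$, the limit graph is a null plane. This proves (a).

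Part (b) is clear for null planes. Any other cyclidic graph is, away from its conics, smoothly foliated by the segments joining $\cA$ to $\cB$. Segments with a common end are concurrent, or parallel if that end is at infinity. This identifies the eigenvalues of $H$, and the proof of Lemma \ref{lem:rays} applies at every interior point. The conics and the vertical segments project to a set of dimension at most one in $(t,x)$-space. This proves (b).

In (c) the limit is not a plane, so the reflections are bounded and the half-cones converge along subsequences. The two components of the lift of the origin converge as well. Neither limit vanishes, because the origin is regular. These components are the ends of the ray, and they determine its velocity and $1/\tau^\pm$ continuously. \qed

\end{document}
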